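\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cJ}{\mathcal J}
\newcommand{\one}{\mathbf 1}
\newcommand{\ba}{\bar\alpha}
\newcommand{\np}[1]{\|#1\|_{2\to p}}
\newcommand{\nq}[1]{\|#1\|_{S^q}}

\begin{document}

\title{\large\bfseries SHARP FOURIER RESTRICTION ESTIMATES FOR LIMIT SETS OF KLEINIAN GROUPS IN HIGHER DIMENSIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the critical exponent in the $L^2\to L^p$ Fourier extension problem for limit sets of Zariski dense convex co-compact Kleinian groups acting on $\R^d$, $d\ge2$. Let $\delta$ be the dimension of the limit set and $s_k$ the largest dimension in which it meets a $k$-sphere. The extension estimate holds, uniformly over M\"obius images of the limit set, for
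\[
p>\max_{0\le k<d}\frac{2(d-k)}{\delta-s_k},
\]
and the uniform estimate fails below this threshold. For explicit families of Schottky groups the threshold is $2d/\delta$, which is optimal for a measure of dimension $\delta$. We deduce the result from a sharp $\Lambda(p)$-type inequality for exponential sums, which also gives an explicit essential spectral gap for convex co-compact hyperbolic manifolds. The proof combines a fourth moment estimate in Schatten classes with Shmerkin's inverse theorem for convolutions.
\end{abstract}

\section{INTRODUCTION}

\subsection{Main results.}
Let $d\ge2$ and let $G$ be the group of M\"obius transformations of $\R^d\cup\{\infty\}$, which is also the isometry group of $\mathbb H^{d+1}$. Let $\Gamma<G$ be a non-elementary convex co-compact discrete group whose limit set $\Lambda$ is not the whole sphere. We choose coordinates in which $\Lambda\subset\R^d$ and write $\delta$ for its Hausdorff dimension. The Patterson--Sullivan measure $\mu$ is Ahlfors $\delta$-regular and comparable to Hausdorff measure on $\Lambda$, see \cite{Sul79}.

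The $L^2$ restriction problem for $\mu$ asks for which $p$ the map $f\mapsto\widehat{f\,d\mu}$ is bounded from $L^2(\mu)$ to $L^p(\R^d)$. The condition $p\ge 2d/\delta$ is always necessary. Further conditions arise when a large part of $\Lambda$ lies near a plane. We show that, up to the endpoint and up to M\"obius transformations, there are no other obstructions.

For $1\le k\le d-1$ let $\mathcal N_k(\rho)$ be the largest size of a $\rho$-separated subset of $\Lambda$ lying within distance $\rho$ of a round $k$-sphere. Affine planes count as spheres. Define
\begin{equation}\label{sk}
s_k:=\limsup_{\rho\to0}\frac{\log\mathcal N_k(\rho)}{\log(1/\rho)},\qquad s_0:=0,\qquad s_d:=\delta,
\end{equation}
and
\[
\theta(p):=\max_{0\le k\le d}\Bigl(\frac{s_k}{2}+\frac{d-k}{p}\Bigr).
\]

\begin{thm}\label{main}
Let $2<p<\infty$ and $\varepsilon>0$. There is $C>0$ such that for every $g\in G$, every $N\ge1$, every $N^{-1}$-separated set $Y\subset g\Lambda\cap B(0,1)$ and all $c_y\in\mathbb C$,
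\[
\Bigl\|\sum_{y\in Y}c_y e^{2\pi i x\cdot y}\Bigr\|_{L^p(B(0,N))}\le CN^{\theta(p)+\varepsilon}\Bigl(\sum_{y\in Y}|c_y|^2\Bigr)^{1/2}.
\]
The statement is false if $\theta(p)$ is replaced by a smaller number.
\end{thm}

Put
\begin{equation}\label{sigma}
\sigma:=\max_{1\le k\le d}\frac{s_k}{k}.
\end{equation}
Then $\theta(p)=d/p$ exactly when $p\le2/\sigma$. In this range Theorem \ref{main} gives square root cancellation: the discretizations of $\Lambda$ are $\Lambda(p)$ sets with constant $O(N^\varepsilon)$. At the other end, $\theta(p)=\delta/2$ exactly when $p\ge p_\Gamma$, where
\[
p_\Gamma:=\max_{0\le k<d}\frac{2(d-k)}{\delta-s_k}.
\]
This leads to the restriction theorem. Write $\mu_g$ for $\delta$-dimensional Hausdorff measure on $g\Lambda\cap B(0,1)$.

\begin{thm}\label{restr}
Suppose that $\Gamma$ is Zariski dense. Then $p_\Gamma<\infty$, and for each $p>p_\Gamma$ there is $C>0$ such that
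\begin{equation}\label{ext}
\|\widehat{f\,d\mu_g}\|_{L^p(\R^d)}\le C\|f\|_{L^2(\mu_g)}\qquad\text{for all }g\in G,\ f\in L^2(\mu_g).
\end{equation}
In particular the same estimate holds for $\mu$. If $p<p_\Gamma$, there is no constant $C$ for which \eqref{ext} holds.
\end{thm}

If $s_k\le k\delta/d$ for all $k$, then $p_\Gamma=2d/\delta$, and the range is optimal for $\mu$ itself apart from the endpoint. In Section \ref{ex} we check this condition for Schottky groups with enough small balls in general position. Other values of $p_\Gamma$ also occur. If $d=2$ and $\Lambda$ contains a round circle, as it does for a compact hyperbolic $3$-manifold with totally geodesic boundary, then $s_1=1$ and $p_\Gamma=2/(\delta-1)>4/\delta$. We do not treat $p=p_\Gamma$. When $p_\Gamma>2d/\delta$, sharpness refers to the estimate uniform in $g$.

Our last result concerns resonances, the poles of the meromorphic continuation of $(-\Delta-d^2/4-\lambda^2)^{-1}$ on $\Gamma\backslash\mathbb H^{d+1}$.

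\begin{thm}\label{gap}
Suppose that $\Gamma$ is torsion-free and orientation preserving, and that $\sigma<1$. Put
\[
\beta:=\frac{(d-\delta)(1-\sigma)}{2}.
\]
For each $\varepsilon>0$, the manifold $\Gamma\backslash\mathbb H^{d+1}$ has finitely many resonances with $\operatorname{Im}\lambda\ge-\beta+\varepsilon$.
\end{thm}

For the Schottky groups just mentioned, $\sigma=\delta/d$. Then $\beta$ is positive and exceeds the Patterson--Sullivan gap $d/2-\delta$ by $\delta^2/(2d)$.

\subsection{Further context and overview.}
Mockenhaupt \cite{Moc00}, Mitsis \cite{Mit02} and Bak--Seeger \cite{BS11} extended the Stein--Tomas theorem to fractal measures. For a $\delta$-regular measure with $|\widehat\mu(x)|\lesssim|x|^{-b/2}$, they obtain the range $p\ge2+4(d-\delta)/b$. See \cite{HL13} for limitations of this approach and \cite{CFO24} for a refinement. Power decay for Patterson--Sullivan measures is due to Bourgain--Dyatlov \cite{BD17} on the line, to Li--Naud--Pan \cite{LNP21} for Schottky groups in the plane, and to Baker--Khalil--Sahlsten \cite{BKS24} in general. Together these results give restriction estimates for $\mu$ for large $p$. Even the best conceivable rate $b=\delta$ would give only $p\ge4d/\delta-2$.

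Fractal measures with a larger range were constructed by Chen--Seeger \cite{CS17} and Shmerkin--Suomala \cite{SS16}, and \L aba--Wang \cite{LW18} reached $p>2d/\delta$ for every $\delta\in(0,d)$. These constructions are random. The last one places a $\Lambda(p)$ set of Bourgain \cite{Bou89} at each scale and multiplies the resulting decoupling inequalities. For a limit set there is no such freedom of choice. Obstructions caused by flat pieces of a measure, including Patterson--Sullivan measures near cusps, are studied by Fraser \cite{Fra26}.

Theorem \ref{gap} uses the reduction of spectral gaps to a fractal uncertainty principle by Dyatlov--Zahl \cite{DZ16}. For $d\ge2$ such principles were proved in \cite{BLT23,BKS24,Coh25,JZZ26}. Their exponents depend on regularity, non-concentration or porosity constants, whereas $\beta$ depends only on dimensions. For surfaces with $\delta$ near $1/2$, an explicit gap depending only on $\delta$ was found by Cohen--Dyatlov \cite{CD26}.

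We prove Theorem \ref{main} by contradiction. As in Dyatlov--Jin \cite{DJ17}, the matrix of exponentials at scale $N^2$ factors into two block diagonal matrices at scale $N$, separated by a diagonal matrix of phases. We measure these matrices in a Schatten norm $S^q$ with $q$ large; Schatten norms appear in restriction theory in the work of Frank--Sabin \cite{FS17}. Interpolation reduces the $S^q$ norm of the product to a fourth moment. For discrete Cantor sets, Cunningham \cite[Lemma 4.2]{Cun26} expanded such a fourth moment and proved submultiplicativity by bounding the phases by one. We keep the phases and average them over small perturbations of $g$. If the true exponent exceeded $\theta(p)$, this average would gain a power of $N$, so a given spatial set could be nearly extremal for very few $g$. But discreteness of $\Gamma$ forces different small pieces of $\Lambda$ to correspond to different $g$. This improves the exponent, which is absurd. The scheme of improving an extremal exponent with an inverse theorem is due to Hochman \cite{Hoc15} and Shmerkin \cite{Shm19}.

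A perturbation of $g$ can act trivially along a subspace, so intermediate dimensions need care. We handle them by choosing an extremal configuration in which first the spatial set, and then the frequency set, spans as few dimensions as possible.

Section 2 collects the geometric and operator-theoretic tools. Theorem \ref{main} is proved in Section 3, and the other two theorems in Section 4.

\section{PRELIMINARIES}

Fix $p\in(2,\infty)$ and define $r$ by $1/r=1/2-1/p$. We write $e(t)=e^{2\pi it}$ and $[N]=\{0,\dots,N-1\}$. Implied constants may depend on $\Gamma$, $p$ and fixed auxiliary parameters. The symbol $o(1)$ refers to $N\to\infty$ and is uniform in all sets and group elements. We regard $\R^j$ as the span of the first $j$ coordinates of $\R^d$, with orthogonal projection $\pi_j$.

Call $g\in G$ \emph{admissible} if $0\in g\Lambda$ and $g\Lambda$ has Euclidean diameter in $[1,\infty]$. Admissibility is preserved by composing with a similarity of ratio at least one that sends a point of $g\Lambda$ to $0$. Let $o=(0,1)$ in the upper half-space. If $g$ is admissible, a geodesic with both ends in $g\Lambda$ passes within bounded distance of $o$. By convex co-compactness, $g^{-1}o$ is within bounded distance of $\Gamma o$. Hence there is a relatively compact set $\cK$ of admissible elements that meets $g\Gamma$ for every admissible $g$.

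An \emph{$N$-net} for an admissible $g$ is an $N^{-1}$-separated subset of $g\Lambda\cap\overline B(0,1/8)$. An \emph{$N$-sample} is a finite family of points of size $O(1)$, within $O(1/N)$ of $g\Lambda$ for some admissible $g$, with $O(1)$ members in each ball of radius $1/N$. After its points are moved by $O(1/N)$, an $N$-sample splits into $O(1)$ translates of $N$-nets.

\begin{lm}\label{flat}
Let $n_k(N)$ be the largest size of an $N$-net within $1/N$ of an affine $k$-plane. Then $\limsup_{N\to\infty}\log n_k(N)/\log N=s_k$ for $0\le k\le d$.
\end{lm}

\begin{proof}
Elements of $\cK$ preserve spheres and are uniformly bi-Lipschitz in the spherical metric. This gives the upper bound and, by Ahlfors regularity, the case $k=d$.

For the lower bound let $k<d$ and $0<s<s_k$. For arbitrarily small $\rho$ there are $n\ge\rho^{-s}$ points of $\Lambda$ that are $\rho$-separated and within $\rho$ of a $k$-sphere $\Sigma$. Let $t$ be the minimum of $1$ and the radius of $\Sigma$, and put $N=t/\rho\gtrsim n^{1/d}$. For a small constant $c$, some ball $B(w,ct)$ with $w\in\Lambda$ contains $\gtrsim n$ of the points. Invert in a sphere of radius $t$ centered at a point of $\Sigma$ at distance comparable to $t$ from $w$. Then apply a similarity of ratio $C/t$ sending the image of $w$ to $0$. For a large constant $C$ the composition is admissible. It maps $\Sigma$ to a plane and has derivative comparable to $1/t$ on $B(w,ct)$. Thus $n_k(N)\gtrsim n\ge N^s$.
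\end{proof}

The next lemma distinguishes limit sets from self-similar sets.

\begin{lm}\label{poles}
Let $g\in\cK$, let $(y_J)$ be an $(8N)^{-1}$-separated family in $g\Lambda\cap B(0,1)$, and put $\phi_J(y)=N(y-y_J)$. Choose $\gamma_J\in\Gamma$ with $g_J:=\phi_Jg\gamma_J\in\cK$. Then a spherical ball of radius $O(1/N)$ contains $g_J^{-1}\infty$ for only $O(1)$ indices $J$.
\end{lm}

\begin{proof}
The point $\phi_Jo=(-Ny_J,N)$ is within bounded hyperbolic distance of $(0,N)$, which lies at distance $\log N$ along the ray from $o$ to $\infty$. Apply $g_J^{-1}$, which moves $o$ a bounded distance. We find that $\gamma_J^{-1}g^{-1}o$ is within bounded distance of the point at distance $\log N$ along the ray from $o$ to $g_J^{-1}\infty$. For the indices in question these points lie in a ball of bounded radius. By discreteness, only $O(1)$ elements $\gamma_J$ occur. Finally, $g\gamma_Jo=\phi_J^{-1}g_Jo$ is within bounded distance of $(y_J,1/N)$, so each $\gamma_J$ comes from $O(1)$ indices.
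\end{proof}

For finite families $W,Y$ in $\R^d$, let $T(W,Y)$ be the matrix $(e(x\cdot y))_{x\in W,\,y\in Y}$. We use the $\ell^2\to\ell^p$ norm $\np{\cdot}$, the Schatten norms $\nq{\cdot}$ and the operator norm $\|\cdot\|$. A matrix $T$ with $n$ rows satisfies
\begin{equation}\label{holder}
\|T\|\le n^{1/r}\np{T}.
\end{equation}

\begin{lm}\label{schur}
Let $u(x)$ and $u'(y)$ take values in fixed bounded subsets of Euclidean spaces, and let $F$ range over a bounded subset of $C^\infty$. Multiplying the entries of a matrix by $F(u(x),u'(y))$ increases each of the above norms by at most a bounded factor.
\end{lm}

\begin{proof}
Cut off $F$ and expand it in an absolutely convergent Fourier series. Each term multiplies the matrix on both sides by diagonal unitary matrices.
\end{proof}

In particular, if $W\subset B(0,O(N))$ and $Y\subset B(0,O(1))$, we may move the points of $W$ by $O(1)$ and those of $Y$ by $O(1/N)$ at the cost of a bounded factor. The norms of $T(W,Y)$ are unchanged by translating either family or by rotating both. They are also monotone and subadditive in each family.

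For $0\le m\le j\le d$, let $D_{j,m}(N)$ be the supremum of $\np{T([N]^j,Y)}$ over all $N$-nets $Y$ such that $\pi_jY$ is within $1/N$ of an affine $m$-plane. Put
\[
\alpha_{j,m}:=\limsup_{N\to\infty}\frac{\log D_{j,m}(N)}{\log N},\qquad \alpha:=\alpha_{d,d}.
\]
Then $\alpha_{j,m}$ is nondecreasing in $m$, and $\alpha_{j,j}$ is nondecreasing in $j$. By the preceding remarks, allowing $N$-samples and distance $O(1/N)$ changes $D_{j,m}(N)$ by at most a bounded factor. Likewise
\begin{equation}\label{compare}
\np{T(W,Y)}\lesssim D_{j,j}(N)
\end{equation}
whenever $Y$ is an $N$-sample and $W\subset B(0,O(N))$ lies within $O(1)$ of an affine $j$-plane and has $O(1)$ points in each unit ball.

We now describe the factorization. Let $W\subset[NM]^j$ and let $Y$ be an $NM$-net for $g$. Write $x\in W$ as $x=Ni+t$ with $t\in[N]^j$. Let $I\subset[M]^j$ be the set of $i$ that occur, and let $W_i$ be the set of $t$ that occur with a given $i$. Choose a maximal $(8N)^{-1}$-separated subset $(y_J)_{J\in\cJ}$ of $Y$ and assign each $y\in Y$ to a nearest $y_J$. The points $N(y-y_J)$ assigned to $J$ form an $M$-net $Y_J$ for $\phi_Jg$. Set
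\[
B_i=T(W_i,(y_J)_{J\in\cJ}),\qquad S_J=T(I,Y_J),\qquad B=\bigoplus_{i\in I}B_i,\qquad S=\bigoplus_{J\in\cJ}S_J.
\]
The target of $S$ and the source of $B$ are both $\ell^2(I\times\cJ)$. Let $Z$ be the diagonal matrix on this space with entries $e(Ni\cdot y_J)$. The entries of $T(W,Y)$ and $BZS$ differ by the factor $e(t\cdot(y-y_J))$, so their norms are comparable by Lemma \ref{schur}. Since $p\ge2$, Minkowski's inequality gives
\begin{equation}\label{submult}
\np{T(W,Y)}\lesssim\np{BZS}\le\max_i\np{B_i}\,\max_J\np{S_J},
\end{equation}
with a constant independent of $N$ and $M$. We call this \emph{factoring at scale $N$}. If the total scale is not a multiple of $N$, we first enlarge it by a bounded factor.

We need the following form of the Araki--Lieb--Thirring inequality. If $X,U\ge0$, $\|Z\|\le1$ and $1\le t\le q$, then
\begin{equation}\label{alt}
\nq{XZU}^q\le\|X^{q/t}ZU^{q/t}\|_{S^t}^t.
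\end{equation}
Indeed, $X^{zq/t}ZU^{zq/t}$ has operator norm at most one on $\operatorname{Re}z=0$ and constant $S^t$ norm on $\operatorname{Re}z=1$. Apply the three lines theorem for Schatten classes \cite[Chapter 2]{Sim05} at $z=t/q$.

Finally we state the part of Shmerkin's inverse theorem that we use, rescaled to the integer lattice.

\begin{thm}[{\cite[Theorem 1.2]{Shm23}}]\label{inverse}
Let $j\ge1$ and $\zeta>0$. For each sufficiently large power of two $M$ there is $\varepsilon_0>0$ such that the following holds for large $n$. Let $\tau_1,\tau_2$ be probability measures on $[M^n]^j$ with $\|\tau_1*\tau_2\|_{\ell^2}\ge M^{-\varepsilon_0n}\|\tau_1\|_{\ell^2}$. Then there are sets $A\subset\operatorname{supp}\tau_1$, $W\subset\operatorname{supp}\tau_2$ and integers $k_0,\dots,k_{n-1}\in[0,j]$ with these properties.
\begin{enumerate}
\item[(i)] $\|\tau_1|_A\|_{\ell^2}\ge M^{-\zeta n}\|\tau_1\|_{\ell^2}$, and $\tau_1$ varies by a factor of at most two on $A$. Each $M$-adic cube of side $M^{b+1}$ meeting $A$ contains at least $M^{k_b-\zeta}$ such cubes of side $M^b$ meeting $A$.
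\item[(ii)] $\tau_2(W)\ge M^{-\zeta n}$. In each $M$-adic cube of side $M^{b+1}$, the $M$-adic cubes of side $M^b$ that meet $W$ all meet a common affine $k_b$-plane.
\end{enumerate}
\end{thm}

\section{PROOF OF THEOREM \ref{main}}

Our aim is to show that $\alpha\le\theta(p)$. Until the final proof in this section we assume that $\alpha>\theta(p)$.

By Cauchy--Schwarz and Lemma \ref{flat}, $\alpha_{j,0}\le s_{d-j}/2+j/p\le\theta(p)$ for every $j$. Fix the least $j$ with $\alpha_{j,j}=\alpha$, and then the least $m$ with $\alpha_{j,m}=\alpha$. Thus $1\le m\le j$. Choose $0<\kappa\le1/p$ with
\begin{equation}\label{kappa}
\max\bigl(\alpha_{j-1,j-1},\ \alpha_{j,m-1},\ d/p\bigr)\le\alpha-\kappa.
\end{equation}
Write $\pi=\pi_j$ and $y=(y',y'',y''')\in\R^m\times\R^{j-m}\times\R^{d-j}$. For $c\in\R^{j-m}$ let $\Pi_c$ be the plane $\{y''=c\}$.

\subsection{Two non-concentration estimates.}
We first show that frequencies near a quadric in $\Pi_c$ cannot be extremal.

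\begin{lm}\label{quadric}
Fix $0<\lambda<1$. Let $Y$ be an $N$-sample within $O(1/N)$ of $\Pi_c$. Let $F(y',y''')$ be a real polynomial of degree at most two whose nonconstant part has norm $\gtrsim1$, and suppose $|F|\lesssim N^{-\lambda}$ on $Y$. Then
\[
\np{T([N]^j,Y)}\le N^{\alpha-\kappa\lambda/8+o(1)}.
\]
\end{lm}

\begin{proof}
We claim that if $2\le\ell\le N$ and an $N$-sample $Y$ lies within $O(1/\ell)$ of an affine hyperplane of some $\Pi_c$, then
\begin{equation}\label{hyper}
\np{T([N]^j,Y)}\lesssim_\varepsilon N^{\alpha+\varepsilon}\ell^{-\kappa/2}.
\end{equation}
By factoring at scale $\ell$, it suffices to treat $N=\ell$. Let $\omega=(\omega',0,\omega''')$ be the unit normal of the hyperplane in $\Pi_c$.

If $|\omega'''|\le\ell^{-1/2}$, then $\pi Y$ is within $O(\ell^{-1/2})$ of an $(m-1)$-plane. Factoring at scale $\lceil\ell^{1/2}\rceil$ and using \eqref{kappa} gives \eqref{hyper}.

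If $|\omega'''|>\ell^{-1/2}$, move $Y$ onto the hyperplane. The modulus of an exponential sum with frequencies in $Y$ is then invariant under translation along $\omega$. The set
\[
W=[\ell]^j+\{t\omega/|\omega'''|:\ t\in\Z,\ 0\le t<\ell^{1/2}\}
\]
is $1$-separated and lies in $B(0,O(\ell))$. By \eqref{compare},
\[
\ell^{1/(2p)}\np{T([\ell]^j,Y)}\le\np{T(W,Y)}\lesssim D_{d,d}(\ell).
\]
Since $\kappa\le1/p$, the claim follows.

Now normalize the nonconstant part of $F$ to have norm one and take $\ell=\lceil N^{\lambda/4}\rceil$. Split $Y$ according to whether $|\nabla F|\le1/\ell$. Some partial derivative of $F$ is an affine function of norm $\gtrsim1$. Since $Y$ is bounded, the part where $|\nabla F|\le 1/\ell$ is either empty or within $O(1/\ell)$ of a hyperplane of $\Pi_c$. So \eqref{hyper} applies to it.

Factor the other part at scale $\ell^2$. For $y$ assigned to $y_J$, Taylor's formula gives $|\nabla F(y_J)\cdot(y-y_J)|\lesssim\ell^{-4}$. Thus each rescaled piece $Y_J$ is within $O(1/\ell)$ of a hyperplane of $\Pi_0$. Apply \eqref{hyper} to these pieces and use \eqref{submult}.
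\end{proof}

Next we show that the large spectrum of a diffuse measure cannot be an extremal spatial set. Put $\widehat\nu(x)=\int e(x\cdot y)\,d\nu(y)$.

\begin{lm}\label{spectrum}
For each $0<\eta<1$ there is $0<c\le\eta$ such that the following holds for large $N$. Let $\nu$ be a probability measure on a ball of radius $O(1)$ in $\R^j$ that gives mass at most $N^{-\eta}$ to each ball of radius $1/N$. Let
\[
\Omega=\{x\in\Z^j\cap(-N,N)^j:\ |\widehat\nu(x)|\ge N^{-c}\}.
\]
Then $\np{T(\Omega,Y)}\le N^{\alpha-c}$ for every $N$-sample $Y$.
\end{lm}

\begin{proof}
Put $\zeta=\kappa\eta/(24d)$. Let $C_0$ be the product of the constants in \eqref{submult} and \eqref{compare}, as applied to nets. Choose $M$ so large that Theorem \ref{inverse} applies and $C_0D_{k,k}(M)\le M^{\alpha_{k,k}+\zeta}$ for all $k\le j$. With $\varepsilon_0$ from that theorem, set
\[
l_0=\lceil j/\varepsilon_0\rceil,\qquad c=\min\Bigl(\frac{\eta}{8l_0},\frac{\kappa\eta}{10d}\Bigr).
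\]
Let $n$ be least with $M^n\ge4(l_0+1)N$, so that $M^n$ is comparable to $N$.

Let $\tau$ be the uniform probability measure on any nonempty $\Omega'\subset\Omega$. There are unimodular numbers $a_x$ such that $f(y)=\sum_x\tau(x)a_xe(x\cdot y)$ satisfies $\int f\,d\nu\ge N^{-c}$. For $l\le l_0$ the polynomial $f^l$ has degree $O(N)$, so it is reproduced by convolution with a Schwartz kernel of width $1/N$. The hypothesis on $\nu$ therefore gives
\[
N^{-2lc}\le\int|f^l|^2\,d\nu\lesssim N^{j-\eta}\int_{[0,1]^j}|f^l|^2\le N^{j-\eta}\|\tau^{*l}\|_{\ell^2}^2.
\]
Consequently
\begin{equation}\label{l2lower}
\|\tau^{*l}\|_{\ell^2}^2\ge M^{-(j-\eta/2)n},\qquad 1\le l\le l_0.
\end{equation}

For $l\le l_0+1$ the norms $\|\tau^{*l}\|_{\ell^2}$ lie in $[M^{-jn/2},1]$. Hence $\|\tau^{*(l+1)}\|_{\ell^2}\ge M^{-\varepsilon_0n}\|\tau^{*l}\|_{\ell^2}$ for some $l\le l_0$. Apply Theorem \ref{inverse} to translates of $\tau^{*l}$ and $\tau$. Property (i) gives
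\[
M^{-2\zeta n}\|\tau^{*l}\|_{\ell^2}^2\le\frac{2}{|A|}\le2M^{\zeta n-\sum_bk_b}.
\]
With \eqref{l2lower} this yields $\sum_b(j-k_b)\ge\eta n/4$. So $k_b<j$ for at least $\eta n/(4d)$ values of $b$. Factor $n$ times at scale $M$ and use (ii), \eqref{compare} and \eqref{kappa}. We obtain
\[
\np{T(W,Y)}\lesssim\prod_{b=0}^{n-1}C_0D_{k_b,k_b}(M)\le M^{n(\alpha+\zeta-\kappa\eta/(4d))}.
\]
Thus every nonempty $\Omega'\subset\Omega$ has a subset of relative size at least $M^{-\zeta n}$ obeying this bound. Removing such subsets one at a time, we exhaust $\Omega$ in at most $M^{2\zeta n}$ steps. Summing gives $\np{T(\Omega,Y)}\lesssim N^{\alpha-\kappa\eta/(8d)}$.
\end{proof}

\subsection{Schatten norms and the fourth moment.}
Let $q\ge\max(4,2r)$ be a large exponent, to be chosen later. A \emph{cylinder} in $[N]^j$ is a set $W'\times[N]^{j-m}$ with $W'\subset[N]^m$. Define
\[
K(N):=\sup_{W,Y}\frac{\nq{T(W,Y)}}{|W|^{1/r}},\qquad \ba:=\limsup_{N\to\infty}\frac{\log K(N)}{\log N},
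\]
where $W$ runs over nonempty cylinders and $Y$ over $N$-nets. Clearly $\ba<\infty$. Since $K(N)\lesssim K(N')$ for $N\le N'\le4N$, the upper limit may be taken along squares. Moreover
\begin{equation}\label{abar}
\ba\ge\alpha.
\end{equation}
To see this, take a net as in the definition of $D_{j,m}(N)$. At a bounded cost we may rotate $\R^j$ and move the frequencies so that they lie in a plane $\Pi_c$. The modulus of an exponential sum is then independent of $x''$, and its dyadic level sets are cylinders. Summing over these gives $D_{j,m}(N)\lesssim K(N)\log N$.

Now factor at scale $N$ a matrix $T(W,Y)$, where $W\subset[N^2]^j$ is a cylinder and $Y$ is an $N^2$-net or a bounded translate of one. The sets $I$ and $W_i$ are cylinders. Call $W$ \emph{regular} if $w/2\le|W_i|\le w$ for some $w$ and all $i\in I$. Every cylinder is a union of $O(\log N)$ regular ones. For regular $W$ put
\begin{equation}\label{norms}
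\lambda_B=N^{\ba}w^{1/r},\qquad\lambda_S=N^{\ba}|I|^{1/r},\qquad\text{so that}\quad\lambda_B\lambda_S\asymp N^{2\ba}|W|^{1/r}.
\end{equation}
Then $\nq{B_i}\le N^{o(1)}\lambda_B$, and
\begin{equation}\label{subcyl}
\nq{\one_RS_J}\le N^{o(1)}\lambda_S\,(|R|/|I|)^{1/r}\qquad\text{for all cylinders }R\subset I.
\end{equation}

From now on we round the $y''$ coordinates of the frequencies in $B_i$ and $S_J$ to $N^{-1}\Z^{j-m}$. By Lemma \ref{schur}, this changes all norms, including that of $BZS$, by bounded factors. It has two consequences.
\begin{enumerate}
\item[(a)] The $(J,J')$ entry of $B_i^*B_i$, and hence of any function of it, vanishes unless $y_J''$ and $y_{J'}''$ have the same rounding.
\item[(b)] $S_JS_J^*$ commutes with cyclic shifts of $i''\in[N]^{j-m}$.
\end{enumerate}
Call a matrix with rows indexed by $I$ \emph{invariant} if it has property (b). Both invariance and \eqref{subcyl} survive restricting the rows to a cylinder, and keeping only the singular values in a given interval.

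\begin{lm}\label{product}
Let $u\ge0$. Suppose the matrices $S_J$ are invariant, satisfy \eqref{subcyl}, and have $\nq{S_J}\le N^{-u+o(1)}\lambda_S$. Then for any matrices $B_i$ with columns indexed by $\cJ$ and any diagonal contraction $Z$,
\[
\nq{BZS}\le N^{-u/2+o(1)}\lambda_S\Bigl(\frac1{|I|}\sum_{i\in I}\nq{B_i}^q\Bigr)^{1/q}.
\]
\end{lm}

\begin{proof}
Take the geometric mean of the two bounds and use $q\ge2r$. This gives $\nq{\one_RS_J}^q\le a^q|R|/|I|$ for all cylinders $R\subset I$, with $a=N^{-u/2+o(1)}\lambda_S$. For each $J$ define $R_{J,0}=I$ and
\[
U_{J,n}=|(\one_{R_{J,n}}S_J)^*|,\qquad R_{J,n+1}=\{i\in R_{J,n}:\ U_{J,n}^q(i,i)>2a^q/|I|\}.
\]
By invariance these sets are cylinders. Taking the trace shows $|R_{J,n+1}|\le|R_{J,n}|/2$, so they are empty after $O(\log N)$ steps.

Let $Z_n$ be the restriction of $Z$ to the pairs $(i,J)$ with $i\in R_{J,n}\setminus R_{J,n+1}$. Then $Z=\sum_nZ_n$. By polar decomposition and \eqref{alt} with $t=2$,
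\[
\nq{BZ_nS}^q\le\sum_{i,J}|Z_n(i,J)|^2\,|B_i|^q(J,J)\,U_{J,n}^q(i,i)\le\frac{2a^q}{|I|}\sum_i\nq{B_i}^q.
\]
Summing the norms over $n$ proves the lemma.
\end{proof}

Some changes of $g$ have no effect on the problem. Let $H<G$ be the group generated by the translations and by $O(j-m)\times O(d-j)$, acting on $(y'',y''')$. We call $[g]=Hg\in H\backslash G$ the \emph{shape} of $g$, and we fix a Riemannian metric on $H\backslash G$. Since $H$ fixes $\infty$, the point $g^{-1}\infty$ is a smooth function of $[g]$.

The Lie algebra of $G$ consists of the vector fields
\[
v(y)=v_0+(t+A)y+2(b\cdot y)y-|y|^2b,\qquad v_0,b\in\R^d,\quad t\in\R,\quad A^T=-A.
\]
Fix a linear complement $\mathfrak m$ to the Lie algebra $\mathfrak h$ of $H$.

\begin{lm}\label{killing}
For $v\in\mathfrak m$ and $|c|\lesssim1$, the nonconstant part of $\pi v|_{\Pi_c}$ has norm $\gtrsim|v|$.
\end{lm}

\begin{proof}
By compactness it suffices to show that $v\in\mathfrak h$ whenever $\pi v$ is constant on $\Pi_c$. The quadratic terms give $2(b\cdot z)\pi z=|z|^2\pi b$ for $z\in\Pi_0$. Since $m\ge1$, we may take $z=e_1$, which gives $\pi b=0$. Taking $z=e_1+(0,0,z''')$ then gives $b=0$. The linear terms give $\pi(t+A)z=0$ on $\Pi_0$. With $z=e_1$ we get $t=0$. By skew-symmetry, $A$ can have nonzero blocks only in the positions $(y'',y'')$ and $(y''',y''')$. Hence $v\in\mathfrak h$.
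\end{proof}

The following proposition is the main step.

\begin{prop}\label{average}
For each $0<\eta<1$ there is $q_0(\eta)$ such that for each $q\ge q_0(\eta)$ there is $c'>0$ with the following property for large $N$. Let $W\subset[N^2]^j$ be a regular cylinder and let $g_0\in\cK$. Suppose we are given at least $N^\eta$ elements $g\in\cK$ whose shapes are $N^{-2}$-separated and within $1/N$ of $[g_0]$, together with an $N^2$-net $Y_g$ for each. Then at least one of them satisfies
\[
\nq{T(W,Y_g)}\le N^{2\ba-c'}|W|^{1/r}.
\]
\end{prop}

\begin{proof}
Put $\lambda=\eta/(3\dim G)$ and $\eta_1=\kappa\lambda/16$. Let $c\le\eta_1$ be given by Lemma \ref{spectrum} for $\eta_1$, and take $q_0=\max(4,2r,4d/c)$. None of these numbers depends on $q$.

\smallskip
\emph{Step 1: only the phases depend on $g$.}
The map $v\mapsto H\exp(v)g_0$ is a chart near $0\in\mathfrak m$, uniformly for $g_0\in\cK$. So we can write $g=k\exp(v/N)g_0$, with $k$ in a compact subset of $H$ and $v\in\mathfrak m$ bounded. The resulting fields $v$ form a $\gtrsim1/N$-separated set $V$ with $|V|\ge N^\eta$. Write $\mathbb E$ for the average over $V$.

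An element of $O(j-m)\times O(d-j)$ maps $W$ to within $O(1)$ of boundedly many translates of $W$. Hence $k$ can be removed at a bounded cost. Take a maximal $N^{-2}$-separated subset of $g_0\Lambda\cap B(0,C)$, with $C$ a large constant, and split it into $O(1)$ parts $Y$ of diameter at most $1/8$. Then
\[
\nq{T(W,Y_g)}\lesssim\sum_Y\nq{T(W,\exp(v/N)Y)}.
\]
Fix one part $Y$ and form the matrices $B$ and $S$ for $T(W,Y)$. If $y$ is assigned to $y_J$, then $\exp(v/N)y=y+v(y_J)/N+O(N^{-2})$. By Lemma \ref{schur},
\[
\nq{T(W,\exp(v/N)Y)}\lesssim\nq{BZ_vS},\qquad Z_v(i,J)=e\bigl(i\cdot(Ny_J+v(y_J))\bigr).
\]
In view of \eqref{norms}, it suffices to show that $(\mathbb E\nq{BZ_vS}^q)^{1/q}$ is smaller than $\lambda_B\lambda_S$ by a power of $N$.

\smallskip
\emph{Step 2: truncation.}
Let $B_i^+$ and $S_J^+$ be obtained from $B_i$ and $S_J$ by discarding the singular values below $N^{-2d/q}\lambda_B$ and $N^{-2d/q}\lambda_S$ respectively. All ranks are at most $N^d$. So the discarded parts have $S^q$ norms at most $N^{-d/q}\lambda_B$ and $N^{-d/q}\lambda_S$. By Lemma \ref{product} they contribute at most $N^{-d/(2q)+o(1)}\lambda_B\lambda_S$.

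Put $X_i=|B_i^+|$ and $U_J=|(S_J^+)^*|$, and define the cylinders
\[
R_J=\{i\in I:\ U_J^q(i,i)>N^{c/2}\lambda_S^q/|I|\}.
\]
Then $|R_J|\le N^{-c/2+o(1)}|I|$. By \eqref{subcyl} and Lemma \ref{product}, the matrices $\one_{R_J}S_J^+$ contribute at most $N^{-c/(4r)+o(1)}\lambda_B\lambda_S$.

It remains to bound $\mathbb E\nq{XZ_v'U}^q$, where $X=\bigoplus X_i$, $U=\bigoplus U_J$, and $Z_v'$ is the restriction of $Z_v$ to the pairs with $i\notin R_J$.

\smallskip
\emph{Step 3: the fourth moment.}
Let $P_i=X_i^{q/2}$ and $Q_J=U_J^{q/2}$. By \eqref{alt} with $t=4$, the quantity $\nq{XZ_v'U}^q$ is at most
\[
\sum_{i,i',J,J'}P_i(J,J')Q_{J'}(i,i')P_{i'}(J',J)Q_J(i',i)\,
\overline{Z_v'(i,J)}Z_v'(i,J')\overline{Z_v'(i',J')}Z_v'(i',J).
\]
Let $\nu_{JJ'}$ be the distribution of $\pi(v(y_{J'})-v(y_J))$ for $v$ uniform in $V$. The average of the last four factors has modulus at most $|\widehat\nu_{JJ'}(i-i')|$. It vanishes unless $i\notin R_J$ and $i'\notin R_{J'}$. By the arithmetic-geometric mean inequality and the symmetry $(i,J)\leftrightarrow(i',J')$,
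\begin{equation}\label{fourth}
\mathbb E\nq{XZ_v'U}^q\le\sum_J\sum_{i\notin R_J}\ \sum_{i',J'}|P_i(J',J)|^2\,|Q_J(i',i)|^2\,|\widehat\nu_{JJ'}(i-i')|.
\end{equation}

Fix $i$ and $J$. The vectors $P_i(\cdot,J)$ and $Q_J(\cdot,i)$ have squared norms $X_i^q(J,J)$ and $U_J^q(i,i)$. Assume both are nonzero, and let $\varphi$ and $\psi$ be their normalizations. We will show that
\begin{equation}\label{gain}
\sum_{i',J'}|\varphi(J')|^2|\psi(i')|^2|\widehat\nu_{JJ'}(i-i')|\le N^{-c+o(1)}.
\end{equation}
Given this, the right side of \eqref{fourth} is at most
\[
N^{-c+o(1)}\sum_J\sum_{i\notin R_J}X_i^q(J,J)U_J^q(i,i)
\le N^{-c/2+o(1)}\frac{\lambda_S^q}{|I|}\sum_i\nq{B_i}^q
\le N^{-c/2+o(1)}(\lambda_B\lambda_S)^q,
\]
which proves the proposition.

\smallskip
\emph{Step 4: proof of \eqref{gain}.}
By the truncation, $\varphi=B_i^*\varphi_0$ and $\psi=S_J\psi_0$ with $\|\varphi_0\|\le N^{2d/q}/\lambda_B$ and $\|\psi_0\|\le N^{2d/q}/\lambda_S$. Using \eqref{holder} and \eqref{abar}, we get for all $E\subset\cJ$ and $E'\subset I$
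\begin{equation}\label{deloc}
\|\one_E\varphi\|\le N^{2d/q-\alpha}\np{B_i\one_E},\qquad
\|\one_{E'}\psi\|\le N^{2d/q-\alpha}\np{\one_{E'}S_J}.
\end{equation}

Call $J'$ \emph{heavy} if $\nu_{JJ'}$ gives mass more than $N^{-\eta_1}$ to some ball of radius $1/N$. If $J'$ is not heavy, apply Lemma \ref{spectrum} to $\nu_{JJ'}$ and take $E'=I\cap(i-\Omega)$ in \eqref{deloc}. This gives
\[
\sum_{i'}|\psi(i')|^2|\widehat\nu_{JJ'}(i-i')|\le N^{-c}+N^{4d/q-2c}\le2N^{-c}.
\]

It remains to bound the mass of $\varphi$ on heavy indices. By (a), the points $y_{J'}$ with $\varphi(J')\ne0$ lie within $O(1/N)$ of the plane $\{y''=y_J''\}$. For $v,\tilde v\in V$ set
\[
E(v,\tilde v)=\bigl\{J'\in\operatorname{supp}\varphi:\ \bigl|\pi(v-\tilde v)(y_{J'})-\pi(v-\tilde v)(y_J)\bigr|\le2/N\bigr\}.
\]
Suppose $|v-\tilde v|>N^{\lambda-1}$. By Lemma \ref{killing}, some component of $\pi(v-\tilde v)/|v-\tilde v|$, minus a constant, satisfies the hypothesis of Lemma \ref{quadric} on these points. Hence by \eqref{deloc},
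\[
\|\one_{E(v,\tilde v)}\varphi\|^2\le N^{4d/q-\kappa\lambda/4+o(1)}\le N^{c-4\eta_1+o(1)}.
\]
A heavy $J'\in\operatorname{supp}\varphi$ belongs to $E(v,\tilde v)$ for a proportion greater than $N^{-2\eta_1}$ of all pairs. The pairs with $|v-\tilde v|\le N^{\lambda-1}$ form a proportion $O(N^{\lambda\dim G-\eta})=O(N^{-2\eta/3})$, which is less than half of this. Averaging over the remaining pairs gives
\[
\sum_{J'\text{ heavy}}|\varphi(J')|^2\le2N^{2\eta_1}N^{c-4\eta_1+o(1)}\le N^{-c+o(1)}.
\]
This proves \eqref{gain}.
\end{proof}

\subsection{Counting extremal shapes.}
Let $W\subset[N]^j$ be a nonempty cylinder. Say that $g\in\cK$ is \emph{$(W,N,\varepsilon)$-extremal} if some $N$-net $Y$ for $g$ satisfies $\nq{T(W,Y)}\ge N^{\ba-\varepsilon}|W|^{1/r}$. Let $\mathcal E(N,\varepsilon)$ be the maximum over $W$ of the largest size of an $N^{-1}$-separated set of shapes of such $g$.

\begin{prop}\label{few}
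Let $0<\eta<1$ and $q\ge q_0(\eta)$. There is $\varepsilon>0$ such that $\mathcal E(N,\varepsilon)\le N^{2\eta}$ for large $N$.
\end{prop}

\begin{proof}
We claim that for $\varepsilon<c'/3$ and large $N$,
\begin{equation}\label{recursion}
\mathcal E(N^2,\varepsilon)\le N^{\eta+7q\varepsilon}\,\mathcal E(N,6\varepsilon).
\end{equation}
At the cost of a factor $O(\log N)$, it suffices to count, for a regular $W$, the shapes of those $g$ that have an $N^2$-net $Y$ with $\nq{T(W,Y)}\ge N^{2\ba-3\varepsilon}|W|^{1/r}$.

For such $g$, Lemma \ref{product} with $u=0$ shows that the mean of $\nq{B_i}^q$ over $i\in I$ is at least $(N^{-4\varepsilon}\lambda_B)^q$. Each term is at most $(N^\varepsilon\lambda_B)^q$. So $\nq{B_i}\ge N^{-5\varepsilon}\lambda_B$ for a proportion at least $N^{-6q\varepsilon}$ of the indices $i$. The family $(y_J)$ is a union of $O(1)$ $N$-nets for $g$, so $g$ is $(W_i,N,6\varepsilon)$-extremal for these $i$.

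By double counting, an $N^{-1}$-separated set of such shapes has at most $N^{6q\varepsilon}\mathcal E(N,6\varepsilon)$ elements. Take a maximal such set. By Proposition \ref{average}, the ball of radius $1/N$ about each of its elements contains fewer than $N^\eta$ of the $N^{-2}$-separated shapes being counted. This proves \eqref{recursion}.

Let $\omega(\varepsilon)=\limsup_N\log\max(1,\mathcal E(N,\varepsilon))/\log N$. This is nondecreasing in $\varepsilon$ and at most $\dim G$. If $N_1^2$ is the least square not below $N$, then $\mathcal E(N,\varepsilon/2)\le\mathcal E(N_1^2,\varepsilon)$ for large $N$. So \eqref{recursion} gives $2\omega(\varepsilon/2)\le\eta+7q\varepsilon+\omega(6\varepsilon)$. Letting $\varepsilon\to0$ yields $\omega(0+)\le\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\alpha>\theta(p)$. Take $\eta=\kappa/2$, $q=q_0(\eta)$, and $\varepsilon$ as in Proposition \ref{few}. Let $W\subset[N^2]^j$ be a regular cylinder and $Y$ an $N^2$-net for some $g\in\cK$. Factor at scale $N$. Each $Y_J$ is an $N$-net for the element $g_J$ of Lemma \ref{poles}.

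Let $E$ be the set of $J$ for which $g_J$ is $(I,N,\varepsilon)$-extremal. The shapes of these elements are covered by $N^\kappa$ balls of radius $1/N$. Lemma \ref{poles} therefore gives $|E|\lesssim N^\kappa$. The Hilbert--Schmidt bound, \eqref{kappa} and \eqref{abar} imply
\[
\nq{B_i\one_E}\le(w|E|)^{1/2}\lesssim N^{d/p+\kappa/2}w^{1/r}\le N^{-\kappa/2}\lambda_B.
\]
For $J\notin E$ we have $\nq{S_J}\lesssim N^{-\varepsilon}\lambda_S$. Applying Lemma \ref{product} separately to $E$ and its complement, we obtain
\[
K(N^2)\le N^{2\ba-\min(\varepsilon,\kappa)/2+o(1)}.
\]
This contradicts the definition of $\ba$. Hence $\alpha\le\theta(p)$.

Translating $x$ only changes the phases of the coefficients. Integrating the bound for $D_{d,d}(N)$ over translates of the lattice therefore proves the estimate when $g\Lambda$ has diameter at least one. If the diameter is $t\in[1/N,1)$, rescaling gives the bound $Ct^{-d/p}(tN)^{\theta(p)+\varepsilon}$, which suffices because $\theta(p)\ge d/p$. If $t<1/N$, then $Y$ has at most one point.

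For sharpness, let $Y$ be an $N$-net of size $n_k(N)$ within $1/N$ of a $k$-plane, and take all $c_y=1$. The sum has modulus $\gtrsim n_k(N)$ on a box with $k$ sides comparable to $1$ and $d-k$ sides comparable to $N$. So the best constant is $\gtrsim n_k(N)^{1/2}N^{(d-k)/p}$. Now apply Lemma \ref{flat}.
\end{proof}

\section{PROOFS OF THEOREMS \ref{restr} AND \ref{gap}}

\subsection{The restriction estimate.}
To remove the factor $N^\varepsilon$ we use the following theorem of Baker--Khalil--Sahlsten \cite[\S1.4]{BKS24}. If $\Gamma$ is Zariski dense, there is $c\in(0,1)$ such that
\begin{equation}\label{decay}
\Bigl|\int e(t\varphi)\psi\,d\mu\Bigr|\le C_A|t|^{-c}
\end{equation}
whenever $\varphi$ is real, $\|\varphi\|_{C^2}+\|\psi\|_{C^1}\le A$, and $|\nabla\varphi|>1/A$ on $\Lambda$.

\begin{proof}[Proof of Theorem \ref{restr}]
Let $\chi\ge0$ be a smooth compactly supported function equal to one on $B(0,2)$. For $g\in\cK$ put $\nu=\chi\,g_*\mu$. Uniformly in $g$, this measure is comparable to Hausdorff measure on $g\Lambda\cap B(0,2)$ and satisfies
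\begin{equation}\label{nu}
\nu(B(y,t))\lesssim t^\delta,\qquad|\widehat\nu(x)|\lesssim|x|^{-c}.
\end{equation}
For the second bound, use a fine partition of unity and apply \eqref{decay} to the phases $\omega\cdot g$ with $|\omega|=1$. On each small ball such a phase agrees with a $C^2$-bounded function whose gradient is nearly constant, and nonzero, on all of $\Lambda$.

By \eqref{nu}, the $1/N$-neighborhood of a hyperplane has measure $O(N^{-c})$. Ahlfors regularity and Lemma \ref{flat} give $s_k\le\delta-c$ for $k<d$. So $p_0:=p_\Gamma$ is finite, and $\theta(p_0)=\delta/2$.

Let $R\ge1$ and partition $\R^d$ into cubes $Q$ of side $1/R$. In each cube of positive measure choose $y_Q$ at random with law $\nu|_Q/\nu(Q)$. These points split into $2^d$ families that are $R^{-1}$-separated. The function $\widehat{f\,d\nu}(x)$ is the expectation of $\sum_Q\nu(Q)f(y_Q)e(x\cdot y_Q)$. Theorem \ref{main}, Minkowski's inequality and $\nu(Q)\lesssim R^{-\delta}$ give
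\begin{equation}\label{local}
\|\widehat{f\,d\nu}\|_{L^{p_0}(B)}\lesssim_\varepsilon R^\varepsilon\|f\|_{L^2(\nu)}
\end{equation}
for every ball $B$ of radius $R$.

We finish with the dyadic argument of Tomas. Write $\widehat\nu=\sum_{n\ge0}\widehat\nu\,\chi_n$, where $\chi_n$ is a smooth dyadic partition of unity with $\|\widehat{\chi_n}\|_1\lesssim1$. By \eqref{local} and its dual, convolution with $\widehat\nu$ has norm $O(R^{2\varepsilon})$ from $L^{p_0'}(B)$ to $L^{p_0}(B)$. Writing $\chi_n$ as a superposition of characters, we get the same bound for $\widehat\nu\chi_n$. This kernel is supported in a ball of radius $O(2^n)$. Summing over cubes of that size shows that it has norm $O(2^{2\varepsilon n})$ from $L^{p_0'}(\R^d)$ to $L^{p_0}(\R^d)$. By \eqref{nu}, its $L^1\to L^\infty$ norm is $O(2^{-cn})$. For $p>p_0$ and small $\varepsilon$, interpolation makes the $L^{p'}\to L^p$ norms summable. This proves the extension estimate for $\nu$.

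An arbitrary nonzero $\mu_g$ becomes dominated by a bounded multiple of such a $\nu$ after a translation and a dilation by a factor $t\ge1$. The dilation multiplies the best constant for Hausdorff measure by $t^{\delta/2-d/p}\ge1$. Thus \eqref{ext} holds for all $g$.

Conversely, suppose \eqref{ext} holds. Take an $N$-net of size $n_k(N)$ near a $k$-plane, and let $f$ be the indicator function of its $1/N$-neighborhood. Then $\|f\|_{L^2(\mu_g)}^2\asymp n_k(N)N^{-\delta}$, and $|\widehat{f\,d\mu_g}|\gtrsim n_k(N)N^{-\delta}$ on a box of volume $\gtrsim N^{d-k}$. By Lemma \ref{flat}, $s_k/2+(d-k)/p\le\delta/2$ for every $k$. That is, $p\ge p_\Gamma$.
\end{proof}

\subsection{The spectral gap.}
We use \cite[Theorem 3]{DZ16}, which reads as follows after stereographic projection. Let $\Phi(x,y)=2\log|x-y|$. For $\chi\in C_c^\infty(\{x\ne y\})$ put
\[
\mathcal B_\chi f(x)=h^{-d/2}\int_{\R^d}e^{i\Phi(x,y)/h}\chi(x,y)f(y)\,dy.
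\]
Write $\Lambda(t)$ for the $t$-neighborhood of $\Lambda$. Suppose that for each $\varepsilon>0$ there is $\rho\in(0,1)$ such that, for all $\chi$ and $C_1$,
\begin{equation}\label{fup}
\|\one_{\Lambda(C_1h^\rho)}\mathcal B_\chi\one_{\Lambda(C_1h^\rho)}\|_{L^2\to L^2}=O(h^{\beta-\varepsilon})\qquad\text{as }h\to0.
\end{equation}
Then the conclusion of Theorem \ref{gap} holds.

\begin{proof}[Proof of Theorem \ref{gap}]
Take $p=2/\sigma$. Then $\theta(p)=d\sigma/2$ and $1/r=(1-\sigma)/2$. By a partition of unity we may assume that $x$ and $y$ range over two fixed balls with disjoint closures.

Let $X$ and $Y$ be $h$-separated subsets of translates of $\Lambda$, lying in these two balls. Put $\mathcal M=(e^{i\Phi(x,y)/h})_{x\in X,y\in Y}$ and $N=h^{-1/2}$. Choose maximal $N^{-1}$-separated subsets $(x_a)$ of $X$ and $(y_J)$ of $Y$, and assign each point to a nearest one. Taylor's formula gives
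\[
\Phi(x,y)=\Phi(x_a,y_J)+(x-x_a)\cdot\nabla_x\Phi(x_a,y_J)+(y-y_J)\cdot\nabla_y\Phi(x_a,y_J)+hF,
\]
where $F$ is a function of $(x_a,N(x-x_a))$ and $(y_J,N(y-y_J))$ that is bounded in $C^\infty$. By Lemma \ref{schur} we may drop $F$. The remaining matrix has the form $BZS$, with $Z$ diagonal and unitary, and with blocks
\[
B_a=T\Bigl(\Bigl(\frac{x-x_a}{2\pi h}\Bigr)_x,\ \bigl(\nabla_x\Phi(x_a,y_J)\bigr)_J\Bigr),\qquad
S_J=T\Bigl(\Bigl(\frac{N\nabla_y\Phi(x_a,y_J)}{2\pi}\Bigr)_a,\ \bigl(N(y-y_J)\bigr)_y\Bigr).
\]
The map $\nabla_x\Phi=-\nabla_y\Phi=2(x-y)/|x-y|^2$ is M\"obius and uniformly bi-Lipschitz in each variable. So in both blocks the spatial points are $\gtrsim1$-separated in $B(0,O(N))$, and the frequencies form an $N$-sample up to a bounded similarity. By \eqref{compare}, the bound $\alpha\le\theta(p)$ and Minkowski's inequality, $\np{\mathcal M}\lesssim h^{-d\sigma/2-\varepsilon}$. Since $|X|\lesssim h^{-\delta}$, \eqref{holder} gives
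\[
\|\mathcal M\|\lesssim h^{-d\sigma/2-\delta(1-\sigma)/2-\varepsilon}=h^{\beta-d/2-\varepsilon}.
\]
By Lemma \ref{schur} the same holds with the factor $\chi(x,y)$ included.

Let $X_0$ be a maximal $h$-separated subset of $\Lambda$. The sets $X_0+t$ with $|t|\lesssim h^\rho$ cover $\Lambda(C_1h^\rho)$. Integrate the last bound over such translates in both variables and apply Cauchy--Schwarz. This bounds the left side of \eqref{fup} by
\[
Ch^{-d/2}h^{d\rho}h^{\beta-d/2-\varepsilon}=Ch^{\beta-d(1-\rho)-\varepsilon}.
\]
Taking $\rho$ close to $1$ proves \eqref{fup}.
\end{proof}

\subsection{Groups with the optimal range.}\label{ex}
Let $2n-1>3^d$. Fix $2n$ points of $\R^d$ such that, for $1\le k<d$, no $k+3$ of them lie on a $k$-sphere. Let $\Gamma_t$ be a Schottky group pairing the balls of radius $t$ about these points, each generator being an inversion in one of the spheres followed by a Euclidean reflection. For small $t$, no $k$-sphere meets more than $k+2$ of the concentric balls of radius $2t$.

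The images of these larger balls under reduced words form a nested family. In it each ball has $2n-1$ children, whose radii are smaller by a factor comparable to $t^2$. M\"obius maps preserve $k$-spheres, so a $k$-sphere meets at most $k+2$ children of any ball. Counting the balls of radius about $\rho$ gives
\[
s_k\le\frac{\log(k+2)}{2\log(1/t)-O(1)},\qquad\delta\ge\frac{\log(2n-1)}{2\log(1/t)+O(1)}.
\]
Since $k+2\le3^k$, we have $s_k<k\delta/d$ for $1\le k<d$ when $t$ is small. In particular the limit set lies in no proper sphere, so $\Gamma_t$ is Zariski dense. For these groups $p_\Gamma=2d/\delta$ and $\sigma=\delta/d$.

\end{document}
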